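\documentclass{amsart}
\usepackage{amssymb}

\title{Smash powers and stable summands of spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Surj}{Surj}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\longto}{\longrightarrow}
\renewcommand{\:}{\colon}

\begin{document}

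\begin{abstract}
We prove that a connected spectrum $B$ is a wedge summand of a suspension
spectrum if and only if, for each prime~$p$, the restriction map from the
$C_p$-fixed points of its $p$-fold smash power to~$B$ has a section.  No
coherence, finiteness or dimension hypothesis is needed.  More generally,
$\Sigma^\infty \Omega^\infty B$ is a natural retract of the limit obtained
by iterating these fixed point constructions.  It follows that the Segal
conjecture for the smash powers of~$B$ holds in split form exactly when $B$
is $p$-adically a stable summand of a space.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a spectrum and $p$ a prime.  The smash power $B^{\wedge p}$ is a
genuine $C_p$-spectrum with geometric fixed points~$B$,
cf.~\cite{HHR16}.  Writing
$$
F_p B = (B^{\wedge p})^{C_p}
\qquad\text{and}\qquad
D_{C_p} B = (B^{\wedge p})_{hC_p} \,,
$$
we therefore have a natural homotopy cofiber sequence
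\begin{equation} \label{eq:NR}
D_{C_p} B \overset{N}\longto F_p B \overset{R}\longto B
	\overset{\delta_p}\longto \Sigma D_{C_p} B \,.
\end{equation}
When $B$ is bounded below, the Segal conjecture for smash powers identifies
$F_p B$ with the homotopy fixed points $(B^{\wedge p})^{hC_p}$, after
$p$-completion.  For $B = S$ the sequence also splits, and it is this
splitting that turns Segal's original conjecture into a calculation.  In this
paper we determine for which spectra it splits.

If $B = \Sigma^\infty Y$ for a based space~$Y$, then the diagonal $Y \to
Y^{\wedge p}$ provides a section to~$R$.  Following Kuhn~\cite{Kuh83}, a
retract of a suspension spectrum is called \emph{spacelike}.  By naturality,
$\delta_p$ is null-homotopic for every spacelike spectrum.  Our first result
is the converse.

\begin{theorem} \label{thm:spacelike}
A spectrum $B$ is spacelike if and only if it is connective, $\pi_0(B)$ is
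free abelian, and
$$
\delta_p \: B \longto \Sigma D_{C_p} B
$$
is null-homotopic for each prime~$p$.
\end{theorem}

The proof is in Section~\ref{sec:integral}.  For connected (i.e.,
$0$-connected) spectra only the last condition remains.  In the language of
Nikolaus--Scholze~\cite{NS18}, it asks that each Tate diagonal $B \to
(B^{\wedge p})^{tC_p}$ lifts to $(B^{\wedge p})^{hC_p}$.  The lifts need not be
coassociative, even up to homotopy, and the lifts at different primes need
not be related.

Kuhn~\cite[Thm.~1.2]{Kuh84} showed that a connected spectrum~$B$ is spacelike
if and only if there is a Snaith splitting
$\Sigma^\infty \Omega^\infty B \simeq \bigvee_{n\ge1} (B^{\wedge
n})_{h\Sigma_n}$.  On its face this is an infinite sequence of conditions,
one for each stage of the Goodwillie tower of $\Sigma^\infty \Omega^\infty$.
The first $k$-invariant of that tower is~$\delta_2$.  Klein~\cite[Thm.~A and
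\S3]{Kle05} proved that its vanishing suffices in the metastable range: an
$r$-connected spectrum with $\delta_2 = 0$ is spacelike if its dimension is at
most $3r+3$, and is a suspension spectrum if $r \ge 1$ and its dimension is at
most $3r+2$.  See Nervo~\cite{Ner26} for a recent treatment of that range.
Beyond it, spaces have been described through infinitely coherent
structures, by Heuts~\cite{Heu21}, Yuan~\cite{Yua23} and
Bachmann--Burklund~\cite{BB24}.  Theorem~\ref{thm:spacelike} shows that
stable summands of spaces are recognized, in all dimensions, by one primary
obstruction for each prime.

Now let $B$ be any connected spectrum.  We show that the maps~$\delta_p$
still govern the counit $\epsilon \: \Sigma^\infty \Omega^\infty B \to B$.
Let $FB$ be the homotopy fiber product over~$B$ of all the~$F_p B$, with
projection $R \: FB \to B$.  Let $F^\infty B$ be the homotopy limit of the
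tower of iterates
\begin{equation} \label{eq:tower}
\dots \longto F^{k+1} B \overset{F^k(R)}\longto F^k B \longto \dots
	\longto FB \overset{R}\longto B \,,
\end{equation}
and write $R^k \: F^k B \to B$ for the projection, for $0 \le k \le \infty$.

\begin{theorem} \label{thm:retract}
For connected spectra~$B$ there are natural maps
$$
\Sigma^\infty \Omega^\infty B \overset{s}\longto F^\infty B
	\overset{t}\longto \Sigma^\infty \Omega^\infty B
$$
and natural homotopies $t s \simeq \id$, $R^\infty s \simeq \epsilon$ and
$\epsilon t \simeq R^\infty$.
\end{theorem}

\begin{corollary} \label{cor:maps}
Let $B$ be a connected spectrum.

(a)
A map $f \: Z \to B$ factors through a suspension spectrum if and only if it
lifts to $F^\infty B$.  If $Z$ is a CW spectrum of dimension~$\le n$, with
$n\ge1$, then it suffices that $f$ lifts to $F^{n!} B$.

(b)
A map $g \: B \to W$ becomes null-homotopic under $\Omega^\infty$ if and only
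if $g R^\infty$ is null-homotopic.

(c)
For any spectrum~$E$, the homology suspension $\widetilde E_*(\Omega^\infty B)
\to E_*(B)$ has the same image as $R^\infty_* \: E_*(F^\infty B) \to E_*(B)$.
\end{corollary}

These are proved at the end of Section~\ref{sec:integral}.
Theorem~\ref{thm:retract} was suggested by the analogy with Kuhn's embedding
theorem~\cite{Kuh94}, whose dual form presents the finite functors on
$\bF_p$-vector spaces as quotients of sums of divided powers.

Finally, let $G$ be a finite $p$-group and $B$ a bounded below spectrum.  The
comparison map
\begin{equation} \label{eq:gamma}
\gamma \: (B^{\wedge G})^G \longto (B^{\wedge G})^{hG}
\end{equation}
is then a $p$-adic equivalence.  For $B = S$ this is Carlsson's
theorem~\cite{Car84}.  For $H_*(B; \bF_p)$ of finite type it is due to
Lun{\o}e-Nielsen--Rognes~\cite[Thm.~5.13]{LNR12} when $G = C_p$, and to
Bergsaker--Rognes~\cite[Thm.~1.1]{BR22} for all~$G$.  The finite type
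condition was removed in~\cite[Thm.~III.1.7]{NS18} for $G = C_p$, and in
general by Nikolaus~\cite{Nik26}, who also reports independent proofs by
Subramanian and by Yang.  Inverting $\gamma$ and passing to geometric
$G$-fixed points gives a natural map
$$
R_G \: ((B^{\wedge G})^{hG})^\wedge_p \longto B^\wedge_p \,.
$$
In particular, any map $\psi \: B^\wedge_p \to (B^{\wedge p})^\wedge_p$ of
spectra with $C_p$-action, where the action on the source is trivial,
determines a self-map $\varphi = R_{C_p} \psi$ of~$B^\wedge_p$.  As for
coalgebras in~\cite{Nik26}, we call $\varphi$ the Frobenius of~$\psi$.

\begin{theorem} \label{thm:padic}
Let $p$ be a prime and $B$ a connected spectrum.  The following are
equivalent.

(a)
$B^\wedge_p$ is a retract of $(\Sigma^\infty Y)^\wedge_p$ for some based
space~$Y$.

(b)
There is a map $\psi \: B^\wedge_p \to (B^{\wedge p})^\wedge_p$ of spectra
with $C_p$-action whose Frobenius is an isomorphism in mod~$p$ homology.

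(c)
$R_G$ has a section for some nontrivial finite $p$-group~$G$.

(d)
$R_G$ has a section for every finite $p$-group~$G$.

\noindent
When these conditions hold there is, for every finite $p$-group~$G$, an
equivalence
$$
((B^{\wedge G})^{hG})^\wedge_p \simeq
	\bigvee_{(H)} ((B^{\wedge H \backslash G})_{hWH})^\wedge_p \,,
$$
where $H$ ranges over the conjugacy classes of subgroups and $WH = N_G(H)/H$.
\end{theorem}

We prove this in Section~\ref{sec:padic}, where we also give examples
delimiting Theorem~\ref{thm:spacelike}.

All three theorems follow from one statement about ideals of maps,
Theorem~\ref{thm:ideals}.  Its proof does not try to make the given sections
coherent.  Instead we show that the obstruction to lifting into the $n$-th
stage of the Goodwillie tower factors through a functor with no linear part,
whose derivatives are retracts of permutation spectra.  Carlsson's theorem
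implies that such obstructions vanish once the previous stage has been split.

\section{Permutation functors and the Segal conjecture}

We work in the $\infty$-category $\Sp$ of spectra, and equations between maps
are understood up to homotopy.  For functors $C, E \: \Sp \to \Sp$ we write
$\Nat(C, E)$ for the spectrum of natural transformations, formed in a larger
universe if necessary, and $[C, E] = \pi_0 \Nat(C, E)$.

We first recall some calculus of functors from~\cite{Goo03}.  It will only be
applied to reduced functors that preserve filtered colimits.  Such a
functor~$C$ has a universal $n$-excisive approximation $C \to P_n C$, and the
homotopy fiber of $P_j C \to P_{j-1} C$ is the $j$-th layer
$$
B \longmapsto (\partial_j C \wedge B^{\wedge j})_{h\Sigma_j} \,.
$$
The derivative $\partial_j C$ is a spectrum with $\Sigma_j$-action, obtained
by multilinearizing the $j$-th cross effect.  Both $P_n$ and $\partial_j$
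preserve homotopy colimits of functors.  Let $\Surj(j,r)$ be the set of
surjections $\{1, \dots, j\} \to \{1, \dots, r\}$.  There is a product formula
\begin{equation} \label{eq:product}
\partial_j(C_1 \wedge \dots \wedge C_r) \simeq
	\bigvee_{\sigma \in \Surj(j,r)}
	\partial_{|\sigma^{-1}(1)|} C_1 \wedge \dots \wedge
	\partial_{|\sigma^{-1}(r)|} C_r \,,
\end{equation}
compatible with the $\Sigma_j$-action and with permutations of the factors.
Indeed, the cross effect of the smash product is a wedge indexed by the
covers of $\{1, \dots, j\}$ by $r$ nonempty subsets, and the covers with
overlaps contribute trivially to the multilinearization.

Let $Q = \Sigma^\infty \Omega^\infty$ and $Q_n = P_n Q$, with canonical map
$e_n \: Q \to Q_n$.

\begin{theorem}[{\cite[Cor.~1.3]{AK02}, \cite[\S3]{Kle05}}] \label{thm:Q}
For each $j\ge1$ we have $\partial_j Q \simeq S$, with trivial action, and
$e_1$ is identified with $\epsilon \: Q \to \id$.  If $B$ is connected, then
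$e_n \: QB \to Q_n B$ is $(n+1)$-connected.
\end{theorem}

Here the $j$-th cross effect of $Q$ is $QB_1 \wedge \dots \wedge QB_j$, and
$\epsilon \wedge \dots \wedge \epsilon$ is its multilinearization.  We also
write $\epsilon$ for the projection $Q_n \to Q_1 = \id$.

\begin{definition}
For a finite $\Sigma_j$-set~$T$, let $D_T B = (T_+ \wedge B^{\wedge
j})_{h\Sigma_j}$.  A \emph{permutation functor of degree $\le n$} is a reduced
$n$-excisive functor~$C$, preserving filtered colimits, such that each
$\partial_j C$ is a retract, as a spectrum with $\Sigma_j$-action, of
$\Sigma^\infty T_+$ for some finite $\Sigma_j$-set~$T$.
\end{definition}

For example, $Q_n$ and the homotopy fibers of the maps $Q_n \to Q_m$ are
permutation functors of degree~$\le n$.  The Segal conjecture enters in the
following form.

\begin{theorem}[\cite{Car84}] \label{thm:carlsson}
Let $P$ be a finite $p$-group and $A$ a finite $P$-set.  The comparison map
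$(\Sigma^\infty_P A_+)^P \to (\Sigma^\infty A_+)^{hP}$ is a $p$-adic
equivalence.
\end{theorem}

For an orbit $A = P/H$ this is the assertion for the $H$-equivariant sphere
spectrum.  The next lemma is a variant of a result of
Lewis--May--McClure~\cite{LMM82}.

\begin{lemma} \label{lem:connective}
Let $G$ and $K$ be finite groups and $A$ a finite $(G \times K)$-set.  Then
$((\Sigma^\infty A_+)_{hK})^{hG}$ is connective.
\end{lemma}

\begin{proof}
Put $M = \Sigma^\infty A_+$ and $X = M_{hK}$.  We first show that
$(X^\wedge_p)^{hG}$ is connective for each prime~$p$.  If $K' \subset K$ is a
Sylow $p$-subgroup, then the transfer exhibits $X^\wedge_p$ as a
$G$-equivariant retract of $(M_{hK'})^\wedge_p$.  Likewise, the $G$-homotopy
fixed points of a $p$-complete spectrum are a retract of those for a Sylow
$p$-subgroup.  We may thus assume that $G$ and $K$ are $p$-groups.

The tom Dieck splitting~\cite[\S V.11]{LMS86} is natural in the $K$-set~$A$,
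so $X$ is a $G$-equivariant retract of $(\Sigma^\infty_K A_+)^K$.  By
Theorem~\ref{thm:carlsson} for~$K$, it follows that $X^\wedge_p$ is a
$G$-equivariant retract of $(M^{hK})^\wedge_p$.  Hence $(X^\wedge_p)^{hG}$ is a
retract of
$$
(M^{h(G \times K)})^\wedge_p \simeq
	((\Sigma^\infty_{G \times K} A_+)^{G \times K})^\wedge_p \,,
$$
where we use Theorem~\ref{thm:carlsson} for $G \times K$.  The right hand side
is connective.

Return to general $G$ and~$K$, and let $\widehat X = \prod_p X^\wedge_p$.
Both $\widehat X_{hG}$ and $\widehat X^{hG}$ are connective, so the Tate
construction $\widehat X^{tG}$ is connective.  The homotopy cofiber of $X \to
\widehat X$ is rational, so $X^{tG} \simeq \widehat X^{tG}$.  The conclusion
follows from the homotopy cofiber sequence $X_{hG} \to X^{hG} \to X^{tG}$.
\end{proof}

The functors $Q^{\wedge j}$ serve as generators in Glasman's
description~\cite{Gla16} of excisive functors by Mackey functors.  Against
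permutation functors, their homotopy orbits behave like projective objects.

\begin{proposition} \label{prop:vanishing}
Let $T$ be a finite $\Sigma_j$-set, with $j\ge1$, and let $E$ be a permutation
functor.  Then
$$
[D_T \circ Q, \Sigma E] = 0 \,.
$$
\end{proposition}

\begin{proof}
We show that $\Nat(D_T \circ Q, E)$ is connective.  This property is preserved
by extensions and retracts in~$E$, and by disjoint unions in~$T$.  We may
therefore assume that $T = \Sigma_j/G$ and $E(B) = (B^{\wedge i})_{hK}$, for
subgroups $G \subset \Sigma_j$ and $K \subset \Sigma_i$.  Then
$$
\Nat(D_T \circ Q, E) \simeq \Nat(Q^{\wedge j}, E)^{hG} \,.
$$
Since $Q$ is a retract of $Q_+ = \Sigma^\infty (\Omega^\infty -)_+$, the
functor $Q^{\wedge j}$ is a $G$-equivariant retract of $Q_+^{\wedge j} \simeq
\Sigma^\infty \Map(\bigvee^j S, -)_+$.  By the Yoneda lemma
$$
\Nat(Q_+^{\wedge j}, E) \simeq E(\textstyle\bigvee^j S)
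	\simeq (\Sigma^\infty A_+)_{hK} \,,
$$
where $A$ is the $(G \times K)$-set of functions $\{1, \dots, i\} \to \{1,
\dots, j\}$.  Now apply Lemma~\ref{lem:connective}.
\end{proof}

\section{Diagonals of prime arity}

Let $U \: F_p B \to B^{\wedge p}$ be the inclusion of fixed points.  The
composite $UN$ is the transfer, so its restriction along $B^{\wedge p} \to
D_{C_p} B$ is the sum of the elements of~$C_p$.  For a based space~$Y$, the
diagonal $\Delta \: Y \to Y^{\wedge p}$ is $C_p$-equivariant and identifies $Y$
with the fixed points.  It induces a natural map
\begin{equation} \label{eq:psi}
\psi_p \: \Sigma^\infty Y \longto F_p \Sigma^\infty Y
\qquad\text{with}\qquad
R \psi_p = \id \quad\text{and}\quad U \psi_p = \Delta \,.
\end{equation}
Taking $Y = \Omega^\infty B$, we get a natural transformation $\psi_p \: Q \to
F_p \circ Q$.

Fix $n\ge2$.  Let $\widetilde V$ be the homotopy fiber product over $Q_{n-1}$
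of the maps $R \: F_p \circ Q_{n-1} \to Q_{n-1}$, for the primes $p \le n$.  By
\eqref{eq:NR} there is a homotopy cofiber sequence
\begin{equation} \label{eq:V}
\bigvee_{p \le n} D_{C_p} \circ Q_{n-1} \longto \widetilde V
	\longto Q_{n-1} \,.
\end{equation}
Each map $F_p(e_{n-1}) \psi_p$ lifts $e_{n-1}$, and together they define a map
$Q \to \widetilde V$.  Let $V = P_n \widetilde V$.  Applying $P_n$ we obtain
maps
$$
Q_n \overset{\eta}\longto V \longto Q_{n-1} \,,
$$
whose composite is the projection in the Goodwillie tower.

\begin{proposition} \label{prop:cofiber}
The homotopy cofiber $C$ of $\eta \: Q_n \to V$ is a permutation functor of
degree $\le n$, and $\partial_1 C \simeq *$.
\end{proposition}

\begin{proof}
For $1 \le j \le n$, consider the finite $\Sigma_j$-set
$$
T_j = \coprod_{p \le n} \Surj(j,p)/C_p \,.
$$
Each fiber of a surjection in $\Surj(j,p)$ has at most $n-1$ elements.  Hence
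\eqref{eq:product} and Theorem~\ref{thm:Q} give
$$
\partial_j(Q^{\wedge p}) \simeq \partial_j(Q_{n-1}^{\wedge p})
	\simeq \Sigma^\infty \Surj(j,p)_+ \,.
$$
The group $C_p$ acts freely on $\Surj(j,p)$, so the left hand term
in~\eqref{eq:V} has $j$-th derivative $\Sigma^\infty T_{j+}$.  For $j < n$ the
map $\partial_j Q_n \to \partial_j Q_{n-1}$ is an equivalence, and therefore
$\partial_j C \simeq \Sigma^\infty T_{j+}$.  In particular $\partial_1 C \simeq
*$, since $T_1$ is empty.  It remains to show that
$$
\partial_n \eta \: S \longto \partial_n V \simeq \Sigma^\infty T_{n+}
$$
has a retraction in spectra with $\Sigma_n$-action.

We claim that on underlying homotopy groups $\partial_n \eta$ sends $1$ to the
sum of all the elements of~$T_n$.  For each $p \le n$, the composite
$$
\widetilde V \longto F_p \circ Q_{n-1} \overset{U}\longto Q_{n-1}^{\wedge p}
$$
induces a homomorphism $\bZ[T_n] \to \bZ[\Surj(n,p)]$ on $\pi_0 \partial_n$.
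It sends each $C_p$-orbit to the sum of its elements, and vanishes on the
summands for the other primes.  These homomorphisms are jointly injective.
By~\eqref{eq:psi} it thus suffices to show that $\partial_n$ of $\Delta \: Q
\to Q^{\wedge p}$ sends $1$ to the sum of all the surjections.  Evaluate on
$B_1 \vee \dots \vee B_n$ and let $Y_i = \Omega^\infty B_i$.  The component
indexed by $\sigma \in \Surj(n,p)$ is induced by
$$
\prod_i Y_i \overset{\Delta}\longto \bigwedge_{k=1}^p \prod_i Y_i
	\longto \bigwedge_{k=1}^p \, \bigwedge_{\sigma(i) = k} Y_i \,.
$$
This is the collapse map to $Y_1 \wedge \dots \wedge Y_n$, followed by a
reordering of the factors.  It induces the identity on cross effects, which
proves the claim.

Next we show that the cardinalities of the $\Sigma_n$-orbits in $T_n$ have no
common prime divisor.  Let $\ell$ be a prime and $P \subset \Sigma_n$ a Sylow
$\ell$-subgroup.  It suffices to find a $P$-fixed point in~$T_n$.  If $P$ is
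not transitive on $\{1, \dots, n\}$, then there is a $P$-invariant element in
$\Surj(n,2)$.  If $P$ is transitive, then $\ell \le n$ and the stabilizer of
$1$ is a proper subgroup of~$P$.  It is then contained in the kernel of a
surjective homomorphism $\chi \: P \to C_\ell$.  The formula $\sigma(g \cdot 1)
= \chi(g)$ defines a surjection onto~$C_\ell$, whose class in
$\Surj(n,\ell)/C_\ell$ is fixed by~$P$.

We can therefore choose integers $a_O$, indexed by the orbits $O \subset T_n$,
with $\sum_O a_O |O| = 1$.  Let $\lambda \: \Sigma^\infty T_{n+} \to S$ be
$a_O$ times the fold map on each summand $\Sigma^\infty O_+$.  Then $\lambda
\circ \partial_n \eta$ is a $\Sigma_n$-equivariant self-map of $S$ of
underlying degree~$1$.  It is thus an equivalence of spectra with
$\Sigma_n$-action, and so $\partial_n \eta$ has a retraction.
\end{proof}

For $n = 2$ the set $T_2$ is a point, and we recover the known equivalence $Q_2
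\simeq F_2$.

\section{Comparison of ideals}

To treat the natural and the $p$-complete statements together, fix a
homological Bousfield localization~$L$ and an $\infty$-category~$\cA$, and let
$\cC$ be the stable $\infty$-category of functors from $\cA$ to $L$-local
spectra.  Smash powers and homotopy orbits preserve $L$-equivalences.  Hence so
do the functors $F_p$, the permutation functors, and the functors built from
these by composition and extension.  Each such functor $C$ acts on $\cC$, by
applying $LC$ objectwise, and we continue to write $C$ for this action.  It is
compatible with composition, natural transformations and homotopy cofiber
sequences.  For a first reading one may take $\cC = \Sp$.

\begin{definition}
Let $I_n$ be the class of maps $f \: Z \to B$ in $\cC$ that lift over
$\epsilon \: Q_n B \to B$.  Let $J$ be the class of maps that lift over $R \:
F_p B \to B$ for each prime~$p$.  For a class of maps~$I$, let $I^k$ be the
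class of composites of $k$ maps in~$I$, and let $I^0$ be the class of all maps.
\end{definition}

By naturality, $I_n$ and $J$ are closed under composition with arbitrary maps
on either side.  Moreover $I_n \subset I_{n-1}$, and $I_1$ contains all maps.
The next argument follows the pattern of the ghost lemma, cf.~\cite{Chr98}.

\begin{proposition} \label{prop:ghost}
Let $1 \le r \le n$ and $m = n-r+1$.  Let $C$ and $E$ be permutation functors
of degree $\le n$, with $\partial_j C \simeq *$ for $j < r$, and let $\theta \:
C \to \Sigma E$ be a natural transformation.  If $f \: Z \to B$ lies in
$(I_m)^m$, then
$$
C(Z) \overset{C(f)}\longto C(B) \overset{\theta_B}\longto \Sigma E(B)
$$
is null-homotopic.
\end{proposition}

\begin{proof}
We use descending induction on~$r$.  Consider the homotopy cofiber sequence
$$
C' \overset{i}\longto C \overset{q}\longto P_r C \,.
$$
Here $C'$ is a permutation functor of degree $\le n$ with $\partial_j C' \simeq
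*$ for $j \le r$.  Since $P_r C$ is the $r$-th layer of~$C$, there are a finite
$\Sigma_r$-set $T$ and maps $\iota \: P_r C \to D_T$ and $\pi \: D_T \to P_r C$
with $\pi \iota = \id$.

Proposition~\ref{prop:vanishing} for $C'$ shows that $\pi D_T(\epsilon) \: D_T
\circ Q \to P_r C$ lifts to a map $\rho \: D_T \circ Q \to C$.  The same
proposition for $E$ shows that $\theta \rho = 0$.  For $j \le n$, each fiber of
a surjection in $\Surj(j,r)$ has at most $m$ elements.  By~\eqref{eq:product},
the map $D_T \circ Q \to D_T \circ Q_m$ is therefore a $P_n$-equivalence.  As
$C$, $P_r C$ and $\Sigma E$ are $n$-excisive, $\rho$ descends to a map
$$
\rho \: D_T \circ Q_m \longto C
\qquad\text{with}\qquad
q \rho = \pi D_T(\epsilon) \quad\text{and}\quad \theta \rho = 0 \,.
$$

Write $f = g f_1$, with $f_1 \: Z \to Y$ in $I_m$ and $g \: Y \to B$ in
$(I_m)^{m-1}$.  Choose a lift $\tilde f_1 \: Z \to Q_m Y$, and let
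$$
h = \rho_Y \circ D_T(\tilde f_1) \circ \iota_Z \circ q_Z \:
	C(Z) \longto C(Y) \,.
$$
Then $\theta_Y h = 0$, and
$$
q_Y h = \pi_Y D_T(f_1) \iota_Z q_Z = (P_r C)(f_1) q_Z = q_Y C(f_1) \,.
$$
Hence $C(f_1) = h + i_Y h'$ for some $h' \: C(Z) \to C'(Y)$.  By naturality,
$$
\theta_B C(f) = \Sigma E(g) \, \theta_Y h + (\theta i)_B \, C'(g) \, h'
	= (\theta i)_B \, C'(g) \, h' \,.
$$
If $r = n$ this vanishes because $C' \simeq *$.  If $r < n$ it vanishes by the
inductive hypothesis for $\theta i \: C' \to \Sigma E$, since $g \in
(I_{m-1})^{m-1}$.
\end{proof}

\begin{theorem} \label{thm:ideals}
For each $n\ge1$ we have $J^{n!-1} \subset I_n$.
\end{theorem}

\begin{proof}
This is clear for $n=1$, so let $n\ge2$.  We claim that each composite
$$
f \: Z \overset{f_1}\longto Z' \overset{f_2}\longto Y \overset{g}\longto B
$$
with $f_1 \in J$, $f_2 \in I_{n-1}$ and $g \in (I_{n-1})^{n-1}$ lies in~$I_n$.
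The theorem then follows by induction, since $n((n-1)!-1) + 1 \le n!-1$.

Let $E$ be the homotopy fiber of $\epsilon \: Q_n \to \id$, with connecting map
$\kappa \: \id \to \Sigma E$.  We must show that $\kappa_B f = 0$.  Let
$$
Q_n \overset{\eta}\longto V \overset{c}\longto C
$$
be the homotopy cofiber sequence of Proposition~\ref{prop:cofiber}, and let $v$
denote the composite $V \to Q_{n-1} \to \id$.  Since $\kappa v \eta = \kappa
\epsilon = 0$, there is a natural transformation $\theta \: C \to \Sigma E$
with $\kappa v = \theta c$.

Choose a lift $\tilde f_2 \: Z' \to Q_{n-1} Y$ of~$f_2$.  The map $\tilde f_2
f_1$ lies in~$J$, so it lifts to $F_p Q_{n-1} Y$ for each $p \le n$.  It
therefore lifts to the homotopy fiber product $\widetilde V(Y)$, and we obtain
a map $u \: Z \to V(Y)$ with $v_Y u = f_2 f_1$.  Now
$$
\kappa_B f = \kappa_B v_B V(g) u = \theta_B c_B V(g) u
	= \theta_B C(g) c_Y u \,.
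$$
By Proposition~\ref{prop:cofiber} we may apply Proposition~\ref{prop:ghost}
with $r = 2$ and $m = n-1$.  It gives $\theta_B C(g) = 0$, as required.
\end{proof}

\begin{proposition} \label{prop:split}
Let $B$ be an object of $\cC$ such that $\delta_p \: B \to \Sigma D_{C_p} B$ is
null-homotopic in $\cC$ for each prime~$p$.  For every permutation functor~$C$
and every $n\ge2$, the projection $(P_n C)(B) \to (P_{n-1} C)(B)$ has a
section.  In particular, $C(B)$ is equivalent to the wedge sum of its layers.
\end{proposition}

\begin{proof}
The identity map of $B$ lies in~$J$, hence in $I_n$ by
Theorem~\ref{thm:ideals}.  Let $E$ be the $n$-th layer of~$C$.
Proposition~\ref{prop:ghost}, with $r=1$ and $f = \id$, shows that the
$k$-invariant $\theta \: P_{n-1} C \to \Sigma E$ vanishes at~$B$.
\end{proof}

\section{The integral case}
\label{sec:integral}

In this section $L$ is the identity functor.

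\begin{proof}[Proof of Theorem~\ref{thm:spacelike}]
A suspension spectrum is connective, has free abelian~$\pi_0$, and has
$\delta_p = 0$ by~\eqref{eq:psi}.  These three properties pass to retracts.

For the converse, suppose first that $B$ is connected.  By
Proposition~\ref{prop:split} each map $Q_n B \to Q_{n-1} B$ has a section.
Composing these gives a section to $\holim_n Q_n B \to Q_1 B = B$.  The
homotopy limit is $\Sigma^\infty \Omega^\infty B$, by Theorem~\ref{thm:Q}, so
$B$ is spacelike.

Now suppose that $B$ is connective, and that $\pi = \pi_0(B)$ is free on a
set~$A$.  The assembly map $\Sigma F_p B \to F_p \Sigma B$ lies over $\Sigma
B$, so $\delta_p$ also vanishes for the connected spectrum $\Sigma B$.  By the
previous case $\epsilon \: Q \Sigma B \to \Sigma B$ has a section.  By the
Hurewicz theorem $\epsilon$ is an isomorphism on $H_1(-; \bZ)$, hence so is the
section.  Consider the composite
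$$
\Sigma B \longto \Sigma^\infty \Omega^\infty \Sigma B
	\longto \Sigma^\infty K(\pi,1) \longto \bigvee_A \Sigma^\infty S^1 \,.
$$
Here $K(\pi,1)$ is modeled by a weak product of circles, and the last map is
the colimit over the finite subsets $A' \subset A$ of the canonical maps
$\Sigma^\infty \prod_{A'} S^1 \to \prod_{A'} \Sigma^\infty S^1$.  All three
maps are isomorphisms on~$H_1$.  Desuspending, we get a map $B \to \bigvee_A S$
that is an isomorphism on~$\pi_0$, and which therefore has a section.  Thus $B
\simeq B' \vee \bigvee_A S$ with $B'$ connected.  Each $\delta_p$ vanishes for
the retract~$B'$, so $B'$ is spacelike, and then so is~$B$.
\end{proof}

For Theorem~\ref{thm:retract} we take $\cA = \Sp$, so that $\cC$ consists of
the endofunctors of~$\Sp$.  The definition of $F$ and the
tower~\eqref{eq:tower} make sense for all spectra.  By naturality, $R^k \: F^k
\to \id$ is also the composite of the $k$ maps $R \: F(F^i) \to F^i$ for $0 \le
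i < k$.  Each of these factors through $F_p(F^i)$ for every~$p$, so
\begin{equation} \label{eq:RkJk}
R^k \in J^k \,.
\end{equation}

The maps $\psi_p$ of~\eqref{eq:psi} combine to a section $\psi \: Q \to F \circ
Q$ to~$R$.  Define $s_k \: Q \to F^k$ by $s_0 = \epsilon$ and $s_{k+1} = F(s_k)
\psi$.  Then $R s_1 = s_0$, and by induction $F^k(R) s_{k+1} = s_k$.

\begin{lemma} \label{lem:generator}
Let $D_{\Sigma_n} B = (B^{\wedge n})_{h\Sigma_n}$ and $k \ge n-1$.  Every
natural transformation $Q \to D_{\Sigma_n}$ factors through $s_k \: Q \to F^k$.
\end{lemma}

\begin{proof}
By the Yoneda lemma $[Q, D_{\Sigma_n}] \cong \pi_0(D_{\Sigma_n} S) \cong \bZ$,
and a generator is given by
$$
QB \overset{\Delta}\longto (QB)^{\wedge n}
	\overset{\epsilon^{\wedge n}}\longto B^{\wedge n}
	\longto D_{\Sigma_n} B \,.
$$
Define natural maps $u_i \: F^i B \to B^{\wedge (i+1)}$ by letting $u_0 = \id$
and letting $u_{i+1}$ be the composite
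$$
F(F^i B) \longto F_2(F^i B) \overset{U}\longto F^i B \wedge F^i B
	\overset{u_i \wedge R^i}\longto B^{\wedge (i+2)} \,.
$$
By~\eqref{eq:psi} we have $u_{i+1} s_{i+1} = (u_i s_i \wedge \epsilon) \Delta$.
Hence $u_{n-1} s_{n-1} = \epsilon^{\wedge n} \Delta$.  The generator thus
factors through $s_{n-1}$, and so also through~$s_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
We construct integers $0 = a_1 < a_2 < \dots$ and natural transformations
$$
t_n \: F^{a_n} \longto Q_n \,,
$$
which commute up to homotopy with the maps in the two towers and satisfy $t_n
s_{a_n} = e_n$.  Start with $t_1 = \id$.

Suppose that $t_{n-1}$ is given.  Let $a = a_{n-1}$, $b = n \cdot n!$ and $a_n
= a+b$.  The tower map $F^{a+b} \to F^a$ is $F^a(R^b)$.  By naturality of
$t_{n-1}$, the composite $t_{n-1} \circ F^a(R^b)$ factors through
$$
Q_{n-1}(R^b) \: Q_{n-1} \circ F^b \longto Q_{n-1} \,.
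$$
By~\eqref{eq:RkJk} and Theorem~\ref{thm:ideals} we have $R^b \in (I_n)^n$.
Hence Proposition~\ref{prop:ghost}, with $r=1$, shows that the composite of
$Q_{n-1}(R^b)$ with the $k$-invariant $Q_{n-1} \to \Sigma D_{\Sigma_n}$ is
null-homotopic in~$\cC$.  Therefore $t_{n-1} \circ F^a(R^b)$ lifts to a natural
transformation $t' \: F^{a_n} \to Q_n$.

The maps $t' s_{a_n}$ and $e_n$ both lift $e_{n-1}$, so their difference comes
from a map $Q \to D_{\Sigma_n}$.  By Lemma~\ref{lem:generator} this map equals
$w s_{a_n}$ for some $w \: F^{a_n} \to D_{\Sigma_n}$.  Subtracting the image of
$w$ from $t'$ gives the required~$t_n$.

A homotopy commutative ladder determines a map of towers, once the homotopies
are chosen.  We obtain natural transformations
$$
Q \overset{s}\longto F^\infty \overset{t_\infty}\longto \holim_n Q_n
$$
such that $R^\infty s = \epsilon$, the projection of $t_\infty$ to $Q_1$ is
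$R^\infty$, and the projection of $t_\infty s$ to each $Q_n$ is~$e_n$.  By
Theorem~\ref{thm:Q}, the composite $t_\infty s$ is then an equivalence on
connected spectra, and it lies over the identity functor.  On connected spectra
we can thus set $t = (t_\infty s)^{-1} t_\infty$, which satisfies $ts = \id$
and $\epsilon t = R^\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
By adjunction, $f$ factors through a suspension spectrum if and only if it
factors through $\epsilon \: QB \to B$, and $\Omega^\infty g$ is null-homotopic
if and only if $g \epsilon = 0$.  The homology suspension is $\epsilon_*$.  By
Theorem~\ref{thm:retract} the maps $\epsilon$ and $R^\infty$ factor through one
another.  This proves (b), (c) and the first part of~(a).

If $f$ lifts to $F^{n!} B$, then it lifts to $Q_n B$ by~\eqref{eq:RkJk} and
Theorem~\ref{thm:ideals}.  When $Z$ has dimension $\le n$ it lifts further
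to~$QB$, by Theorem~\ref{thm:Q}.
\end{proof}

\section{The $p$-complete case}
\label{sec:padic}

We now fix a prime~$p$, let $L$ be $p$-completion, and let $\cC$ be the
$\infty$-category of $p$-complete spectra.

\begin{lemma} \label{lem:otherprimes}
For each spectrum~$B$ and each prime $\ell \ne p$, the map $\delta_\ell \: B
\to \Sigma D_{C_\ell} B$ becomes null-homotopic after $p$-completion.
\end{lemma}

\begin{proof}
The composite of $N$ with the comparison map $F_\ell B \to (B^{\wedge
\ell})^{hC_\ell}$ is the norm map.  Its homotopy cofiber is $(B^{\wedge
\ell})^{tC_\ell}$, which vanishes mod~$p$ because $\ell$ acts invertibly on
$B^{\wedge \ell}/p$.  Hence $N^\wedge_p$ is split injective.
\end{proof}

\begin{lemma} \label{lem:fixedpoints}
Let $G$ be a finite group.  Then $C(B) = (B^{\wedge G})^G$ is a permutation
functor of degree $\le |G|$, with $j$-th layer
$$
\bigvee_{(H),\ [G:H] = j} (B^{\wedge H \backslash G})_{hWH} \,.
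$$
The map $C \to P_1 C = \id$ is the map to the geometric $G$-fixed points.
\end{lemma}

\begin{proof}
Filter $X^G$, for a genuine $G$-spectrum~$X$, by the families of subgroups of
index $\ge j$.  By isotropy separation~\cite[Ch.~V]{LMS86} this is a finite
decreasing filtration, with $j$-th quotient the wedge sum of the $(\Phi^H
X)_{hWH}$ over the conjugacy classes of subgroups of index~$j$.  For $X =
B^{\wedge G}$ there is a natural equivalence $\Phi^H X \simeq B^{\wedge H
\backslash G}$, where $WH$ acts by freely permuting the cosets,
cf.~\cite[Prop.~2.1]{BR22}.  The $j$-th quotient is thus $D_T B$, where $T$ is
the disjoint union of the $\Sigma_j$-sets $\Sigma_j/WH$.  Since this quotient
is $j$-homogeneous, the filtration is the one given by the Goodwillie tower.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
We show that each condition is equivalent to the vanishing
of~$(\delta_p)^\wedge_p$.  We use the $p$-adic equivalence~\eqref{eq:gamma} to
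identify $R_G$ with the $p$-completion of the map $(B^{\wedge G})^G \to B$.

Suppose that $(\delta_p)^\wedge_p = 0$.  By Lemma~\ref{lem:otherprimes},
Proposition~\ref{prop:split} applies to~$B^\wedge_p$.  For the functors $Q_n$
it gives a section to
$$
(\Sigma^\infty \Omega^\infty B)^\wedge_p \simeq \holim_n \, (Q_n B)^\wedge_p
	\longto B^\wedge_p \,,
$$
which proves~(a).  For the functors of Lemma~\ref{lem:fixedpoints} it gives~(d)
and the stated wedge decomposition.  Clearly (d) implies~(c).  It also
implies~(b), since a section to $R_{C_p}$ is a map $\psi$ whose Frobenius is
the identity.

Conversely, (a) implies $(\delta_p)^\wedge_p = 0$ by~\eqref{eq:psi} and
naturality in~$\cC$.  If (b) holds, then $\varphi$ is a mod~$p$ homology
isomorphism between bounded below $p$-complete spectra, hence an equivalence,
and $\psi \varphi^{-1}$ is a section to~$R_{C_p}$.  If (c) holds, choose a
normal subgroup $K \lhd G$ of index~$p$.  The map $(B^{\wedge G})^G \to B$
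factors as
$$
(B^{\wedge G})^G \longto (\Phi^K B^{\wedge G})^{G/K} \simeq F_p B
	\overset{R}\longto B \,,
$$
so $R_{C_p}$ again has a section.  In both cases $(\delta_p)^\wedge_p = 0$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:spacelike} is sharp in the following three respects.

(a)
One must allow retracts.  For $p$ odd, $\Sigma^\infty BC_p$ has a wedge summand
whose mod~$p$ cohomology consists of the classes in positive degrees congruent
to $1$ or $2$ modulo $2p-2$.  It has a class $y \in H^2$ with $P^1 y \ne 0$,
while $H^4 = 0$.  In a space this would give $y^p \ne 0$ and $y^2 = 0$, so the
summand is not a suspension spectrum.

(b)
No prime can be omitted.  The spectrum $B = S^1 \cup_{\alpha_1} e^{2p-1}$,
where $\alpha_1$ has order~$p$ and equals the Hopf map if $p=2$, is not
spacelike, since its mod~$p$ cohomology is not unstable.  For $\ell \ne p$ the
class $\delta_\ell$ lies in a finitely generated abelian group.  It vanishes
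after $\ell$-completion, where $B$ splits as a wedge of spheres, and after
completion at any other prime by Lemma~\ref{lem:otherprimes}.  Hence
$\delta_\ell = 0$.

(c)
The condition is not determined by mod~$p$ cohomology.  The homotopy cofiber of
multiplication by $4$ on $\Sigma^\infty \bR P^4$ has the same mod~$2$
cohomology as $\bR P^4 \vee \Sigma \bR P^4$, as a module over the Steenrod
algebra.  Kuhn--McCarty~\cite{KM13} show that the homology spectral sequence of
its Goodwillie tower has a nonzero $d^3$-differential.  By
Proposition~\ref{prop:split} it is therefore not spacelike.
\end{remark}

\end{document}
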